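\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fF}{\mathfrak{F}}
\DeclareMathOperator{\bias}{bias}

\title{Monochromatic sums and products in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove Hindman's conjecture for polynomials over a finite field: every finite coloring of $\F[t]$ admits arbitrarily large finite sets whose subset sums and subset products all have one color. Together with the recent theorem over $\N$, this settles the conjecture in every infinite integral domain.
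\end{abstract}

\section{Introduction}

Folkman's extension of Schur's theorem (see \cite{grs}) finds, in any finite coloring of $\N$, a set of $k$ numbers whose nonempty subset sums share a color. Passing to the powers of $2$ gives the same statement for products. Hindman \cite{hindman} conjectured that one set and one color can serve for both operations. For $k=2$ the pattern is $\{x,y,x+y,xy\}$.

The conjecture makes sense in any infinite integral domain. The two basic cases are $\Z$ and $\F_p[t]$, since all the others follow from these. We prove the second.

\begin{theorem}\label{main}
Let $\F$ be a finite field and $k\in\N$. For every finite coloring of $\F[t]$ there are distinct nonzero $x_1,\dots,x_k$ such that all the elements
$$\sum_{j\in I}x_j,\qquad \prod_{j\in I}x_j\qquad(\emptyset\ne I\subseteq[k])$$
have the same color.
\end{theorem}

Theorem \ref{general} is stronger, as it allows coefficients in the sums. For example, it gives monochromatic sets $\{x,y,xy\}\cup\{x+ay:\deg a\le n\}$ for every $n$.

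Progress on Hindman's problem came first in fields. Green and Sanders \cite{gs} found $\{x,y,x+y,xy\}$ in large prime fields, and Bergelson and Moreira \cite{bm} obtained a part of this pattern in infinite fields. Bowen and Sabok \cite{bs} found the whole pattern in $\mathbb{Q}$, and Alweiss \cite{alweiss} then proved the conjecture over $\mathbb{Q}$ for all $k$. Those proofs translate by quotients of the variables, which is not possible in a ring. For rings, Moreira \cite{moreira} obtained $\{x,x+y,xy\}$ in a class that includes $\Z$ and $\F[t]$, and Bowen \cite{bowen} treated two colors in $\N$. Density theorems for partial patterns in $\N$ are due to Richter \cite{richter} and to Richter and Tsinas \cite{rt}. A recent preprint of OpenAI \cite{openai} proves the full conjecture in $\N$.

These results do not give Theorem \ref{main}. Compactness carries a theorem from characteristic zero only to fields whose characteristic is large in terms of $k$ and the number of colors, and $\F[t]$ contains no infinite field. To our knowledge even the case $k=2$ of Theorem \ref{main} is new. Combining the theorem with \cite{openai} removes every restriction on the domain.

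\begin{cor}\label{domains}
For all $r$ and $k$ there is $n$ with the following property. Every $r$-coloring of an integral domain with more than $n$ elements admits $k$ distinct nonzero elements whose nonempty subset sums and subset products have one color.
\end{cor}

The proof of Theorem \ref{main} has two halves. In the first we show that, when counting the pattern, the colors of the sums can be replaced by models that are locally polynomial. In the second we show that these models take the same value at a sum and at its leading term. This happens with a probability that does not depend on the complexity of the models.

We do not claim this architecture as our own. To the best of our understanding, the following devices all appear in the proof over $\N$ in \cite{openai}: the interleaved blocks and their divisor weights, the removal of the products by inserting primes, the choice of scales by Ramsey's theorem, and the uses of concatenation and of nilpotent recurrence. The insertion of primes goes back to \cite{richter} in this context, and the repeated rescaling of the variables goes back to \cite{alweiss}. No result of \cite{openai} is used in the proof of Theorem \ref{main}.

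The main new ingredient is in Section \ref{sec:align}. Over $\Z$ the models are nilsequences, and one can take roots in nilpotent Lie groups. In characteristic $p$ the models are nonclassical polynomials, whose degree is much larger than $p$, and no such roots are available. We show instead that a translation which is defined only for one family of polynomials extends to a symmetry of the joint distribution of all polynomials, and that these symmetries generate a nilpotent group of bounded class. The hypothesis of this lifting lemma is verified using analytic rank and a sieve in two stages.

\section{Uniformity norms, phase polynomials and nilpotent recurrence}\label{sec:tools}

This section collects the results that we quote. Let $\mu$ be a finitely supported probability measure on an abelian group, invariant under a finite subgroup $H$. Put
$$\|f\|_{U^s(H)}^{2^s}=\E_{y\sim\mu}\E_{h\in H^s}\prod_{\omega\in\{0,1\}^s}f(y+\omega\cdot h),$$
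with the usual conjugations if $f$ is complex. This is the average over the cosets of $H$ of the $2^s$-th power of the Gowers norm. The norm can only increase when $s$ increases or $H$ shrinks.

Let $V$ be a finite vector space over $\F_p$. A \textbf{phase polynomial} of degree at most $j$ on $V$, or on a coset of $V$, is a map $P$ into $\Z[1/p]/\Z$ whose differences of order $j+1$ vanish. Its differences of order $j$ define a multilinear form $d^jP$ on $V^j$. With $e(x)=\exp(2\pi ix)$, the \textbf{bias} of a multilinear form $\Phi$ is $\E\, e(\Phi)\in[0,1]$. Thus $\bias(d^jP)=\|e(P)\|_{U^j}^{2^j}$. Restricting any of the arguments of a form to subspaces does not decrease its bias, and $\bias(\Phi+\Phi')\ge\bias(\Phi)\bias(\Phi')$; see \cite{lovett}.

\begin{theorem}\label{polys}
Fix $p$, $j\ge1$ and $\varepsilon>0$. The following hold uniformly in $V$.
\begin{itemize}
\item[(i)] If $\deg P\le j$, then $P$ takes values in a coset of $p^{-j}\Z/\Z$ and $\deg(pP)\le\max(j-p+1,0)$. Moreover $P=pP'$ for some $P'$ of degree at most $j+p-1$.
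\item[(ii)] If $|f|\le1$ and $\|f\|_{U^j}\ge\varepsilon$, then $|\E f e(P)|\ge c(\varepsilon)>0$ for some $P$ of degree less than $j$.
\item[(iii)] If $\deg P\le j$ and $\bias(d^jP)\ge\varepsilon$, then $P$ is a function of $O_\varepsilon(1)$ phase polynomials of degree less than $j$.
\item[(iv)] If $|f|\le1$ and $\|f\|_{U^j}$ is close enough to $1$, then $f$ is within $\varepsilon$ in $L^1$ of a constant multiple of $e(P)$, for some $P$ of degree less than $j$.
\end{itemize}
\end{theorem}

Parts (i)--(iii) are due to Tao and Ziegler \cite{tz}, and for (iv) see \cite{et}. Suppose that $|F|\le1$ and that on each coset of $H$ the function $F$ is determined by $D$ phase polynomials of degree less than $s$. Then (i) and a Fourier expansion give
\begin{equation}\label{dual}
|\E_\mu fF|\le p^{sD}\|f\|_{U^s(H)}.
\end{equation}

We need the Bessel inequality for uniformity norms only in the case of subgroups.

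\begin{theorem}[Tao, Ziegler \cite{concat}]\label{bessel}
For every $s$ and $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. Let $H,H'$ be independent copies of a random finite subgroup preserving $\mu$, and let $|f|\le1$. If $\E\|f\|_{U^{2s-1}(H+H')}\le\varepsilon'$, then $\E\|f\|_{U^s(H)}\le\varepsilon$.
\end{theorem}

Part (i) of the next statement is the dense model theorem \cite{gowers,rttv}. Part (ii) is due to Dodos and Kanellopoulos \cite{dk}, and rests on the densification method of \cite{cfz}.

\begin{theorem}\label{dense}
For all $s\ge2$ and $\varepsilon>0$ there are $n$ and $\varepsilon'>0$ such that the following hold.
\begin{itemize}
\item[(i)] Let $\mathcal T$ be a family of $[-1,1]$-valued functions on a finite probability space, and let $0\le f\le\nu$. Suppose that $|\E(\nu-1)\phi|\le\varepsilon'$ for every product $\phi$ of between $0$ and $n$ members of $\mathcal T$. Then some $0\le g\le1$ satisfies $|\E(f-g)\phi|\le\varepsilon$ for all $\phi\in\mathcal T$.
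\item[(ii)] Let $|f|\le\nu$ be real functions on a finite abelian group, with $\|\nu-1\|_{U^{2s}}\le\varepsilon'$. Suppose that $\E_{y,h}f(y)\prod_{\omega\in\{0,1\}^s\setminus\{0\}}\phi_\omega(y+\omega\cdot h)\le\varepsilon'$ for all $[-1,1]$-valued $\phi_\omega$. Then $\|f\|_{U^s}\le\varepsilon$.
\end{itemize}
\end{theorem}

The last tool is the nilpotent IP van der Waerden theorem. It does not require the group to be finitely generated.

\begin{theorem}[Bergelson, Leibman \cite{bl}]\label{nilpotent}
Let a nilpotent group $G$ act minimally by homeomorphisms on a compact metric space. Let $O$ be a nonempty open set, and let $(g^{(j)}_n)_{n\in\N}$ be finitely many sequences in $G$. Then there are a finite nonempty $\alpha\subseteq\N$ and $x\in O$ such that $\big(\prod_{n\in\alpha}g^{(j)}_n\big)x\in O$ for every $j$, the products being taken in increasing order.
\end{theorem}

The usual formulation gives a point that all these products move by less than $\varepsilon$. To obtain the form above, take an open $O'\neq\emptyset$ with closure in $O$, cover the space by finitely many translates $hO'$, and apply the usual formulation to all the sequences $hg_n^{(j)}h^{-1}$.

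\section{Sampling the variables}\label{sec:sample}

From now on $R=\F[t]$, where $\F$ has characteristic $p$. We fix $k\ge2$, a coloring $\chi:R\to[r]$, and a finite set $A\subseteq R$ containing $0$ and $1$. Write $|a|=|\F|^{\deg a}$ and
$$H(a,n)=\{h\in aR:\deg h<n\}.$$
The letter $\ell$ always denotes a monic irreducible. For a vector $v$ and a set $I$ of indices we write $v_I=\prod_{j\in I}v_j$.

\subsection{Chains}
Our elements $x_d$ will be products of random variables $z_1,\dots,z_m$, multiplied by constants.

\begin{definition}
\mbox{}
\begin{itemize}
\item A \textbf{block} is a set $B\subseteq[m]$ with at least two elements. Its \textbf{head} is $\max B$, and its \textbf{tail} is the rest of $B$.
\item A \textbf{chain} is a sequence of blocks $B_1,\dots,B_k$ whose tails $T_d$ and heads $i_d$ satisfy $T_k<\dots<T_1<i_k<\dots<i_1$.
\item A vector $c\in(R\setminus\{0\})^m$ is \textbf{divisible} if $\prod_{j>a}c_j$ divides $c_a$ for every $a$.
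\end{itemize}
\end{definition}

Coordinatewise products of divisible vectors are divisible.

\begin{lemma}\label{ramsey}
There is $m$ such that every $r$-coloring of the subsets of $[m]$ admits a chain all of whose nonempty unions have the same color.
\end{lemma}

\begin{proof}
By Folkman's theorem there is $n$ such that every $r$-coloring of $[n]$ admits $n_1,\dots,n_k\ge2$ whose nonempty subset sums lie in $[n]$ and have one color. By Ramsey's theorem, for large $m$ there is an $n$-element subset of $[m]$ in which the color of a set depends only on its size. Inside it, choose a chain with $|B_d|=n_d$.
\end{proof}

Fix this $m$. Let $w$ be a large integer, to be chosen last, and let $W$ be the product of all $\ell$ of degree at most $w$. An element of $R\setminus\{0\}$ is \textbf{smooth} if all its irreducible factors divide $W$. To a divisible vector $c$ we attach the vector
$$\kappa_j=W^{2^{m-j}}c_j .$$
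Then $\kappa_a$ is a multiple of $W\prod_{j>a}\kappa_j$. Hence in every chain
\begin{equation}\label{ratio}
\kappa_{B_j}/\kappa_{B_d}\in WR\qquad(j>d).
\end{equation}
All the vectors $c$ that we use will be chosen before $w$, so we may assume that their entries, and the nonzero elements of $A$, are smooth.

\subsection{Weights}
We work in a countably saturated nonstandard extension, with Loeb measures, and apply the results of Section \ref{sec:tools} by transfer. The integer $w$ is standard. We write $o(1)$ for an infinitesimal. We write $o_w(1)$ for a quantity whose standard part is bounded by a function of $w$ that tends to $0$ and depends only on data chosen before $w$.

Fix an unbounded integer $w_1$, and let $W_1$ be the product of all $\ell$ with $w<\deg\ell\le w_1$. Write $N\prec N'$ if $N'$ exceeds every tower of exponentials of standard height with $N$ on top. A \textbf{scale} is an integer $N\succ w_1$.

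To sample from the measure $\mu_N$, choose a degree uniformly in $[N,2N)$, and then choose a uniform monic $y\equiv1\pmod W$ of that degree. Thus $\mu_N(y)=|W|/(N|y|)$ on its support, and $\mu_N$ is invariant under $H(W,N)$. Put
$$\theta(y)=\frac{|W_1|}{\varphi(W_1)}1_{(y,W_1)=1}.$$
A \textbf{variable of scale $N$} is a random element with law $\theta\mu_N$. If $\sigma$ is a product of at most $m$ independent variables of given scales, the associated \textbf{weight} is
$$\nu(y)=\theta(y)\,\E_\sigma|\sigma|1_{\sigma\mid y},\qquad\text{and we put}\qquad\bar\nu=\frac{1+\nu}2 .$$
The empty product gives $\nu=\theta$. Let $z$ be an independent variable whose scale $N$ is $\succ$ all the scales in $\sigma$. The formula for $\mu_N$ shows that
\begin{equation}\label{law}
\sigma z\text{ has law }\nu\mu_N,\text{ up to $o(1)$ in total variation.}
\end{equation}

Let $P$ be a scale that is $\succ$ all the scales in the weights under discussion. Let $q$ be a random monic irreducible with $q\equiv1\pmod W$ and $P\le\deg q\le P^2$, chosen with probability proportional to $1/|q|$. We write $\q$ for a tuple of independent copies of $q$. Note that $\nu(qy)=\nu(y)$.

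A quantity is \textbf{negligible} if it stays infinitesimal when multiplied by any standard power of the maximum of the weights. We use the prime number theorem in progressions for $R$, with square root error term \cite{rosen}. It shows that $Z=\sum1/|q|$ has order $\log P$, so $1/Z$ is negligible. Let $y\sim\mu_N$ with $N\succ P$. For each fixed $q$, the law of $qy$ is $|q|1_{q\mid\cdot}\,\mu_N$ up to a negligible error. Also
\begin{equation}\label{tk}
\E_y\big(\E_q|q|1_{q\mid y}-1\big)^2\le1/Z .
\end{equation}
So, after averaging over $q$, the law of $qy$ is $\mu_N$ up to a negligible error.

Call $\Delta\in R[\q]$ \textbf{admissible} if it is a nonzero polynomial modulo every $\ell\nmid W$, and its degree and its number of variables are bounded independently of $w$. A nonzero polynomial that does not depend on $w$ is admissible for large $w$. Products and smooth multiples of admissible polynomials are admissible. We always discard the negligible events that two entries of $\q$ coincide or that an admissible polynomial vanishes at $\q$.

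\begin{lemma}\label{forms}
Let $\nu_1,\dots,\nu_n$ be weights, with $n$ independent of $w$, and let $L_1,\dots,L_n$ be linear forms with coefficients in $R[\q]$. Suppose that each form has a coefficient that is a smooth multiple of a monomial, and that any two of the forms have an admissible $2\times2$ minor. Suppose that, given $\q$, the variables of the forms are independent and are uniform modulo every element of degree at most $P$ that is coprime to $W$. Then
$$\E_\q\Big|\E\prod_a\nu_a(L_a)-1\Big|=o_w(1).$$
The same holds with any of the $\nu_a$ replaced by $\bar\nu_a$.
\end{lemma}

\begin{proof}
Only the $\ell$ that can divide $W_1$ or one of the $\sigma_a$ matter. Each form is nonzero modulo each such $\ell$. Call $\ell$ bad if it divides the value at $\q$ of one of the chosen minors.

Fix $\q$ and $\sigma_1,\dots,\sigma_n$. The expectation over the variables is a product of local factors. The factor at $\ell\mid W_1$ is $1+O(|\ell|^{-2})$, or $1+O(|\ell|^{-1})$ if $\ell$ is bad. For the other $\ell$, let $e_a$ be the exponent of $\ell$ in $\sigma_a$. The factor is
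$$K_\ell(e)=|\ell|^{\sum e_a}\,\mathbb P(\ell^{e_a}\mid L_a\text{ for all }a).$$
It equals $1$ if at most one $e_a$ is positive. Otherwise the probability is at most $|\ell|^{-\max e_a}$, and at most $|\ell|^{-1-\max e_a}$ if $\ell$ is not bad. Therefore
\begin{equation}\label{local}
\sum_e|K_\ell(e)-1|\prod_a\frac{(e_a+1)^m}{|\ell|^{e_a}}=O\big(|\ell|^{-2}+1_{\ell\text{ bad}}|\ell|^{-1}\big).
\end{equation}

A variable of scale $N$ is divisible by a given $g$ coprime to $WW_1$ with probability at most $2/|g|$. Indeed, each degree of the cofactor that is at least $\deg WW_1$ contributes $1/(N|g|)$, and the smaller degrees contribute $o(1/|g|)$ in total. So $\sigma_a$ is divisible by $\prod\ell^{e_\ell}$ with probability at most $2^m\prod(e_\ell+1)^m|\ell|^{-e_\ell}$. Expand $\prod_\ell(1+(K_\ell-1))$, average over the $\sigma_a$ and use \eqref{local}. We get
$$\Big|\E\prod_a\nu_a(L_a)-1\Big|\ll\prod_\ell\Big(1+O\big(|\ell|^{-2}+1_{\ell\text{ bad}}|\ell|^{-1}\big)\Big)-1 .$$
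Up to a negligible error, $\q$ is uniform on the units modulo the product of the relevant $\ell$. So the events that $\ell$ is bad may be treated as independent, and each has probability $O(1/|\ell|)$ by admissibility. The average over $\q$ is thus $O(\sum_{\ell\nmid W}|\ell|^{-2})=o_w(1)$. The last assertion follows by expanding.
\end{proof}

In particular, let $\Delta$ be admissible and divisible by $W$, and let $P^3\le n\le N$. Expanding the norm, taken with respect to $\mu_N$, gives
\begin{equation}\label{uniform}
\E_\q\|\nu-1\|^{2^s}_{U^s(H(\Delta(\q),n))}=o_w(1)
\end{equation}
for every $s$ chosen before $w$.

\begin{lemma}\label{gcd}
Let $\Delta$ be admissible. There is a standard power $Q$ of $W$, not depending on the scale $P$, such that $\gcd(\Delta(\q),\Delta(\q'))$ divides $Q$ with probability $1-o_w(1)$ for independent $\q,\q'$.
\end{lemma}

\begin{proof}
Let $\ell\nmid W$. If $\deg\ell\le P/4$, then $q$ lies in a given class modulo $\ell$ with probability $O(1/|\ell|)$. For larger $\ell$, counting all monic elements of the class bounds this probability by $P^2|\F|^{-P/4}$. Up to a constant factor, the same bounds hold for the probability that $\ell\mid\Delta(\q)$.

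So a common factor of the first kind occurs with probability $O(\sum_{\ell\nmid W}|\ell|^{-2})$. One of the second kind occurs with probability $o(1)$, since $\Delta(\q')$ has $O(P^2)$ irreducible factors. Finally, for $\ell\mid W$ the limiting distribution of $\q$ is Haar measure on an open set of $\ell$-adic tuples, in which the zeros of $\Delta$ form a null set. Hence, with probability as close to $1$ as we wish, the smooth part of $\Delta(\q)$ divides a fixed standard power of $W$.
\end{proof}

\section{Replacing the colors by polynomial models}\label{sec:models}

We use scales
$$P_1\prec M_1\prec N_1\prec P_2\prec\dots\prec P_m\prec M_m\prec N_m,$$
and independent variables $z_j$ of scale $N_j$. Given a chain and a divisible vector $c$, let $\nu_d$ be the weight associated with $z_{T_d}$, and put $\mu_d=\mu_{N_{i_d}}$. The irreducibles $\q$ are taken at scale $P=P_{i_k}$, which lies above all the tails of the chain and below all its heads.

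A \textbf{sum form} is a linear form
$$L(y)=y_d+\sum_{j>d}a_j\frac{\kappa_{B_j}}{\kappa_{B_d}}\,y_j,\qquad a_j\in A\text{ not all zero}.$$
We write $d=d(L)$. If $x_j=\kappa_{B_j}y_j$, then $\kappa_{B_d}L(y)=x_d+\sum_{j>d}a_jx_j$. Norms of a function attached to the index $d$ are taken with respect to $\mu_d$.

\subsection{Removing the products}

\begin{prop}\label{count}
There are $s\ge2$ and $C$, depending only on $k$ and $A$, with the following property. Let $\cC$ be a finite set of divisible vectors. For large $w$ there is an admissible $\Delta$, divisible by $W$, such that the following holds for all scales, all chains and all $c\in\cC$. Let $|g_I|\le1$ for $\emptyset\ne I\subseteq[k]$, and let $|f_L|\le2\bar\nu_{d(L)}$ for each sum form $L$, all these functions being real and internal. Then for each sum form $L_0$,
\begin{multline*}
\Big|\E_{y_d\sim\mu_d}\prod_d\nu_d(y_d)\prod_Ig_I(y_I)\prod_Lf_L(L(y))\Big|\\
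\le C\Big(\E_\q\|f_{L_0}\|^{2^s}_{U^s(H(\Delta(\q),M_{i_k}))}\Big)^{1/C}+o_w(1).
\end{multline*}
\end{prop}

\begin{proof}
Write $f_0=f_{L_0}$, and let $J$ be the set of variables occurring in $L_0$. Note that $|J|\ge2$.

\emph{Step 1.} We remove the factors $g_I$ with $|I|\ge2$, one at a time. At every stage we have an average $\Lambda$ of the same shape as the given one, with an additional average over $\q$, and the following hold.
\begin{itemize}
\item Each form is obtained from a sum form by multiplying its coefficients by squarefree monomials in $\q$, and no entry of $\q$ occurs in two coefficients of one form.
\item No two forms are proportional over the field of rational functions in $\q$.
\item The functions may depend on $\q$ and obey the original bounds. A distinguished form with set of variables $J$ carries the function $f_0$.
\end{itemize}
In the coordinates $x_j=\kappa_{B_j}y_j$, each form is the quotient of a form that does not depend on $w$ by a smooth element. So Lemma \ref{forms} applies to these forms together with the coordinate forms $y_j$.

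Let $g_I$ be the factor to be removed, and let $q$ be a new irreducible. If there is $a\in J\setminus I$, replace $y_a$ by $qy_a$. Otherwise choose distinct $a,b\in J\subseteq I$, replace $(y_a,y_b)$ by $(qy_a,y_b/q)$, and insert the factor $|q|1_{q\mid y_b}$. By \eqref{tk} and the remarks around it, after averaging over $q$ this changes $\Lambda$ negligibly.

The following factors do not depend on $q$: the function $g_I(y_I)$, the weights $\nu_j(y_j)$, and the $f_L(L(y))$ for those $L$ that involve no altered variable. Their product is at most a constant times
$$\rho(y)=\prod_j\nu_j(y_j)\prod_{\text{such }L}\bar\nu_{d(L)}(L(y)).$$
By Lemma \ref{forms}, $\rho$ has average $O(1)$. Apply the Cauchy--Schwarz inequality with weight $\rho$, and expand the square of the average over $q$ using two copies $q,q'$. The terms with $q=q'$ are negligible. In the second case substitute $qq'y_b$ for $y_b$ in the other terms.

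We obtain $|\Lambda|^2\ll\Lambda'+o(1)$. Here $\Lambda'$ contains $\rho$ and two copies of each remaining factor. In the first case the copies are evaluated at $qy_a$ and at $q'y_a$. In the second they are evaluated at $(qy_a,q'y_b)$ and at $(q'y_a,qy_b)$.

The two copies of $g_{I'}$ combine into one bounded function of $y_{I'}$. Two forms from the same copy remain non-proportional. Two forms from different copies are not proportional either. Indeed, each has at least two variables, one of them altered, so a ratio of two coefficients depends on $(q,q')$ differently in the two copies. Since $a\in J$, the distinguished form is duplicated, and we keep one of its copies as the distinguished form. Thus $\Lambda'$ has the required shape.

\emph{Step 2.} We are left with $\E_\q\E_y\prod_{a=0}^{n}f_a(L_a(y))$, where the forms now include the coordinates, $L_0$ is the distinguished form, and $|f_a|\le2\bar\nu_{(a)}$ for suitable weights $\nu_{(a)}$. The number $n$ is bounded in terms of $k$ and $A$, and we let $s$ be such a bound.

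For each $b$ choose $v_b\in WR[\q]^k$ such that $L_b(v_b)=0$ and $L_a(v_b)$ is admissible for all $a\ne b$. To do so, work in the coordinates $x_j$. The kernel of $L_b$ is not covered by the kernels of the other forms, so it contains a suitable polynomial vector that does not depend on $w$. Then multiply this vector by $W\prod_j\kappa_{B_j}$.

Let $\Delta$ be $W$ times the product of the $L_0(v_b)$, $b\ne0$, over all the finitely many choices of the chain, of $c$ and of the original form $L_0$. Rescale the $v_b$ so that $L_0(v_b)=\Delta$ for $b\ne0$.

Let $u_0,\dots,u_n$ be uniform of degree less than $M_{i_k}-\deg\Delta(\q)$. Replacing $y$ by $y+\sum_bv_bu_b$ preserves the measure, and afterwards the $a$-th factor does not depend on $u_a$. Apply the Cauchy--Schwarz inequality in $u_1,\dots,u_n$ in turn, as in \cite{gt}. At step $a$ we bound the copies of $f_a$ by their weights and use these as the weight, whose average is $O(1)$ by Lemma \ref{forms}. The $2^n$-th power of our average is then at most a constant times
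\begin{equation}\label{cs}
\E\ \Xi\prod_{\omega\in\{0,1\}^n}f_0\Big(L_0(y)+\Delta\sum_{b\ge1}u_b^{(\omega_b)}\Big),
\end{equation}
where
$$\Xi=\E_{u_0}\prod_{a=1}^n\ \prod_{\omega\in\{0,1\}^{[n]\setminus\{a\}}}\bar\nu_{(a)}\Big(L_a\Big(y+v_0u_0+\sum_{b\in[n]\setminus\{a\}}v_bu_b^{(\omega_b)}\Big)\Big).$$

Consider the average of $(\Xi-1)^2$ times the product of the $2^n$ weights that dominate the copies of $f_0$. Expand it using two copies of $u_0$. Since $L_a(v_b)$ is admissible for $a\ne b$, Lemma \ref{forms} applies to every term, and the average is $o_w(1)$. So we may replace $\Xi$ by $1$ in \eqref{cs}.

It remains to identify the law of $L_0(y)$ for fixed $\q$. The coefficient of $y_d$, where $d=\min J$, is a monomial $g$ in $\q$. Another variable occurs in $L_0$ with a coefficient coprime to $g$, and it makes $L_0(y)$ uniform modulo $g$. By \eqref{ratio}, $L_0(y)$ is therefore uniform among the monic elements congruent to $1$ modulo $W$ of degree $\deg(gy_d)$. So its law is $\mu_d$ up to a negligible error. Hence \eqref{cs} equals $\E_\q\|f_0\|^{2^n}_{U^n(H(\Delta(\q),M_{i_k}))}+o_w(1)$, and the proposition follows.
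\end{proof}

\subsection{Constructing the models}
Put $s'=2s-1$. The next proposition gives models that are polynomial on the large cosets at scale $M_{i_d}$, but are accurate at the small scale $M_{i_k}$.

\begin{prop}\label{models}
For every $\varepsilon>0$ there is $D$ with the following property. Let $\cC$ be a finite set of divisible vectors, let $w$ be large, and let $\Delta$ be as in Proposition \ref{count}. There are a standard power $Q$ of $W$ and a choice of scales such that the following holds. For every chain, every $d<k$, every value $\kappa_{B_d}$ arising from $\cC$ and every color $\gamma$, put
$$f(y)=\nu_d(y)1_{\chi(\kappa_{B_d}y)=\gamma}.$$
Then there is an internal function $S$ with values in $[0,1]$ such that
\begin{itemize}
\item[(i)] on each coset of $H(Q,M_{i_d})$, $S$ is a function of $D$ phase polynomials of degree less than $s'$;
\item[(ii)] $\E_\q\|f-S\|^{2^s}_{U^s(H(\Delta(\q),M_{i_k}))}\le\varepsilon$;
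\item[(iii)] $\E_{\mu_d}f1_{S<\eta}\le\eta+\varepsilon$ for every $\eta>0$.
\end{itemize}
\end{prop}

\begin{proof}
Before $w$, choose $\varepsilon_1$ small in terms of $\varepsilon$, then $\tau$ small in terms of $\varepsilon_1$, then $D=\lceil1/\tau\rceil$, and then $\varepsilon_2$ small in terms of $\varepsilon$ and $D$. Take $Q$ from Lemma \ref{gcd}.

\emph{Step 1: a bounded model.} Fix the scales of a tail, larger scales $P\prec N$, a value of $\kappa_{B_d}$ and a color. These data determine $\nu$ and $f$. Put $H_\q=H(Q\Delta(\q),P^3)$. We claim that some $0\le g\le1$ satisfies
\begin{equation}\label{fg}
\E_\q\|f-g\|^{2^{s'}}_{U^{s'}(H_\q)}\le\varepsilon_2
\end{equation}
with respect to $\mu_N$. Let $\mathcal T$ consist of the functions
$$y\mapsto\E_\q\E_{h\in H_\q^{s'}}\prod_{\omega\ne0}\phi_{\q,\omega}(y+\omega\cdot h),\qquad|\phi_{\q,\omega}|\le1 .$$
In a product of $n$ such functions, translate all $n$ tuples $h$ by one common tuple from $H'=H(\prod_{j\le n}Q\Delta(\q_j),P^3)$. The Gowers--Cauchy--Schwarz inequality then bounds the correlation of the product with $\nu-1$ by the average of $\|\nu-1\|_{U^{s'}(H')}$. This is $o_w(1)$ by \eqref{uniform}. So Theorem \ref{dense}(i) gives $0\le g\le1$ such that $f-g$ has arbitrarily small correlation with $\mathcal T$.

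The $\phi_{\q,\omega}$ can be chosen separately for each $\q$ and each coset of $H_\q$. Together with \eqref{uniform} in degree $2s'$, this shows that Theorem \ref{dense}(ii) applies to $(f-g)/2$ and $\bar\nu$ for all but an arbitrarily small proportion of the pairs ($\q$, coset). The remaining pairs contribute little by H\"older's inequality, since the average of $\|\bar\nu\|_{U^{2s'}}^{2^{2s'}}$ is $O(1)$. This proves \eqref{fg}.

\emph{Step 2: the choice of scales.} For $P\prec M\prec N$ and $n\le D+1$, consider the partitions $\mathcal B$ obtained by cutting each coset of $H(Q,M)$ into the common level sets of $n$ phase polynomials of degree less than $s'$. Let $\mathcal E(M,n)\in[0,1]$ be the largest value of $\|\E(g\mid\mathcal B)\|_2^2$ for such a partition.

Start from an infinite $\prec$-increasing sequence of scales. Given $n$, the size of the tail, $\kappa_{B_d}$ and the color, $\mathcal E$ is a function of an increasing tuple of scales: those of the tail, followed by $P,M,N$. There are finitely many such functions. By Ramsey's theorem we pass to a subsequence on which each of them varies by at most $\tau$. Take $P_1,M_1,N_1,\dots,P_m,M_m,N_m$ from this subsequence.

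\emph{Step 3: the polynomial model.} Given the chain and $d$, take $g$ from Step 1 with $P=P_{i_k}$ and $N=N_{i_d}$. Choose $n\le D$ with $\mathcal E(M_{i_d},n+1)\le\mathcal E(M_{i_d},n)+\tau$. Let $\mathcal B$ attain $\mathcal E(M_{i_d},n)$, and put $S=\E(g\mid\mathcal B)$, with $S=0$ outside the support of $\mu_d$. This gives (i). By Step 2,
$$\mathcal E(M_{i_k},n+1)\le\|S\|_2^2+2\tau .$$
It follows that $\|g-S\|_{U^{s'}(H(Q,M_{i_k}))}\le\varepsilon_1$. Otherwise Theorem \ref{polys}(ii) applies on a positive proportion of the cosets of $H(Q,M_{i_k})$. Cutting these cosets by $\mathcal B$ and one more phase polynomial then raises the energy by more than $2\tau$.

We have $H(a,M)+H(a',M)=H(\gcd(a,a'),M)$ whenever $M\ge\deg(aa')$. So by Lemma \ref{gcd}, with probability $1-o_w(1)$ the sum of two independent copies of $H(\Delta(\q),M_{i_k})$ contains $H(Q,M_{i_k})$. Theorem \ref{bessel} now shows that $\E_\q\|g-S\|_{U^s(H(\Delta(\q),M_{i_k}))}$ is small. Since $H_\q\subseteq H(\Delta(\q),M_{i_k})$, this and \eqref{fg} give (ii).

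Finally, $H_\q\subseteq H(Q,M_{i_d})$. So \eqref{dual} and \eqref{fg} give $|\E(f-g)1_{S<\eta}|\le\varepsilon$. As $\E g1_{S<\eta}=\E S1_{S<\eta}\le\eta$, we obtain (iii).
\end{proof}

\section{Lifting translations and aligning the models}\label{sec:align}

Consider a block with head $i$ and tail $T$. Adding $u$ to $z_Tz_i$ amounts to adding $u/z_T$ to $z_i$. In a field, this is a translation that acts at once on all blocks with head $i$. In $R$ it is not defined. We construct a substitute that acts on phase polynomials in $z_i$.

\subsection{Extending a translation}
Let $V$ be a hyperfinite vector space over $\F_p$. Let $\cP_j$ be the group of internal phase polynomials of degree at most $j$ on $V$ with values in a standard finite group. Let $\cA_j$ be the $\sigma$-algebra that they generate. Call a form \textbf{biased} if its bias is not infinitesimal.

For $P\in\cP_j$ with $j\geq1$ there are two possibilities. If $d^jP$ is biased, then $P$ is $\cA_{j-1}$-measurable by Theorem \ref{polys}(iii). If not, then $e(P)$ is orthogonal to each $e(P')$ with $P'\in\cP_{j-1}$, and hence to $L^2(\cA_{j-1})$. So the $P$ with $d^jP$ biased form a subgroup $\mathcal K_j$. It contains $\cP_{j-1}$ and $p\cP_j$.

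A \textbf{symmetry} is a measure-preserving automorphism $U$ of the measure algebra of $\cA_{s'}$ such that $UP-P\in\cP_{j-1}$ for all $P\in\cP_j$ and $1\le j\le s'$. Symmetries act faithfully on $\cP_{s'}$, and act trivially on each quotient of the series $0\subseteq\cP_0\subseteq\dots\subseteq\cP_{s'}$. Therefore they form a nilpotent group of class at most $s'$.

\begin{lemma}\label{lift}
Let $V\subseteq V'$ be hyperfinite spaces and let $u\in V'$. Let $\fF$ be a group of internal phase polynomials of degree at most $s'$ on $V'$, each with values in a standard finite group, and suppose that $\fF$ is closed under translation by $u$. Suppose that for every $1\le j\le s'$ and every $P\in\fF$ of degree at most $j$,
\begin{itemize}
\item[(a)] if $d^jP$ is biased on $V'$, then $P$ is a function of finitely many members of $\fF$ of degree less than $j$;
\item[(b)] if $d^jP$ is not biased on $V'$, then it is not biased on $V$.
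\end{itemize}
Then there is a symmetry $U$ with $U(P|_V)=P(\cdot+u)|_V$ for all $P\in\fF$.
\end{lemma}

\begin{proof}
We construct $U$ on $\cA_j$ by induction on $j$, starting from the identity on the trivial algebra $\cA_0$. Besides the two required properties in degrees at most $j$, we maintain the following one, which is modeled on \cite{hk}.
\begin{itemize}
\item[$(*)$] For all $n\ge1$ and all $f_\omega\in L^\infty(\cA_j)$, $\omega\in\{0,1\}^n$, the average $\E_{x,h}\prod_\omega f_\omega(x+\omega\cdot h)$ is unchanged when $f_\omega$ is replaced by $Uf_\omega$ for all $\omega$ with $\omega_n=1$.
\end{itemize}

\emph{Definition of $U$ on $\cA_j$.} Choose a basis of the members of $\fF$ of degree at most $j$, modulo those whose form is biased on $V'$. By (b), its restriction to $V$ is independent in the $\F_p$-vector space $\cP_j/\mathcal K_j$. Extend it to a family $(P_\beta)$ representing a basis of that space.

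The $P_\beta$ and $\cA_{j-1}$ generate $\cA_j$. Every integer combination of the $P_\beta$ that is nontrivial modulo $p$ gives a phase orthogonal to $L^2(\cA_{j-1})$. Consequently, conditionally on $\cA_{j-1}$, the $P_\beta$ are independent, and each is uniform on the $p$ roots of $pP_\beta\in\cP_{j-1}$.

We choose $D_\beta\in\cP_{j-1}$ with
\begin{equation}\label{root}
pD_\beta=U(pP_\beta)-pP_\beta .
\end{equation}
If $P_\beta$ comes from $P\in\fF$, take $D_\beta=(P(\cdot+u)-P)|_V$. Then \eqref{root} holds by induction, applied to $pP$. For the other $\beta$ we use Theorem \ref{polys}(i). If $j<p$, then $pP_\beta$ is constant and we take $D_\beta=0$. If $j\ge p$, then by induction the right side of \eqref{root} has degree at most $j-p$, so it has a root of degree at most $j-1$.

Set $UP_\beta=P_\beta+D_\beta$. By \eqref{root} and the description of the conditional law, this extends $U$ to a measure-preserving automorphism of $\cA_j$. By (a), a member of $\fF$ of degree at most $j$ is, on all of $V'$, an integer combination of the chosen basis plus a function of members of $\fF$ of lower degree. So $U$ acts on its restriction as translation by $u$.

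\emph{Proof of $(*)$.} By linearity and density we may assume that
$$f_\omega=e\Big(\sum_\beta c_{\beta,\omega}P_\beta\Big)f'_\omega,\qquad c_{\beta,\omega}\in\Z,\quad f'_\omega\in L^\infty(\cA_{j-1}),$$
with finitely many $\beta$. Identify $\omega$ with a subset of $[n]$.

Suppose first that $\sum_{\omega\supseteq I}c_{\beta,\omega}\not\equiv0\pmod p$ for some $\beta$ and some $I$ with $|I|\le j$. Consider the form $d^j$ of the phase polynomial $\sum_{\beta,\omega}c_{\beta,\omega}P_\beta(x+\omega\cdot h)$ on $V^{n+1}$. Restrict one of its arguments to each coordinate $h_i$ with $i\in I$, and restrict the others to the coordinate $x$. The result is $d^j$ of $\sum_\beta(\sum_{\omega\supseteq I}c_{\beta,\omega})P_\beta$, which is not biased. So the whole form is not biased. The $f'_\omega$, the $Uf'_\omega$ and the $e(D_\beta)$ are all $\cA_{j-1}$-measurable, so both averages in $(*)$ vanish.

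Otherwise, since the map $(c_\omega)\mapsto(\sum_{\omega\supseteq I}c_\omega)_I$ is invertible over $\Z$, we can write $c_{\beta,\omega}=c'_{\beta,\omega}+pc''_{\beta,\omega}$ with $\sum_{\omega\supseteq I}c'_{\beta,\omega}=0$ whenever $|I|\le j$. As functions of $\omega$, both $P_\beta(x+\omega\cdot h)$ and $\omega_nD_\beta(x+\omega\cdot h)$ are combinations of the monomials $\prod_{i\in I}\omega_i$ with $|I|\le j$. Hence the terms with coefficients $c'$ cancel in both averages. What remains is $\cA_{j-1}$-measurable, and $(*)$ follows by induction.

\emph{Lowering the degree.} Let $P\in\cP_j$. Apply $(*)$ with $n=j+1$ and $f_\omega=e((-1)^{|\omega|}P)$. The original average is $1$. It follows that the differences of order $j$ of $UP-P$ vanish almost everywhere. By Theorem \ref{polys}(iv), $UP-P$ agrees almost everywhere with a member of $\cP_{j-1}$.
\end{proof}

Hypothesis (b) will come from the following observation.

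\begin{lemma}\label{coprime}
Let $\sigma_0,\dots,\sigma_j$ and $W$ be pairwise coprime, with degrees summing to at most $n$. Suppose that a $j$-linear form on $H(W,n)$ has bias at least $\beta$ on each $H(W\sigma_a,n)$. Then its bias on $H(W,n)$ is at least $\beta^{(j+1)^j}$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the spaces $V_a=H(W\prod_{b\ne a}\sigma_b,n)$ span $H(W,n)$. Write $H(W,n)$ as a direct sum of subspaces $V'_a\subseteq V_a$. The form is then a sum of $(j+1)^j$ forms, namely its restrictions to the products $V'_{a_1}\times\dots\times V'_{a_j}$ composed with the projections. In each product some index $b$ is missing, so all the factors lie in $H(W\sigma_b,n)$. Thus each summand has bias at least $\beta$, and the bias of a sum is at least the product of the biases.
\end{proof}

\subsection{Choosing the constants}
Fix $i\in[m]$, a number $r'$ of colors and a finite set $\Lambda$ of divisible vectors. Say that $B'$ \textbf{follows} $B$ if $B=B_d$ and $B'=B_j$ for some chain and some $j>d$. Then $B'$ is disjoint from $B$, and has a smaller minimum and a smaller maximum.

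A \textbf{level} is a pair $(B,\rho)$, where $B$ is a block with head $i$ and $\rho\in R\setminus\{0\}$. Let $G$ be the free nilpotent group of class $s'$ on the symbols $g(B,\rho,B',a)$, where $(B,\rho)$ is a level, $B'$ follows $B$, and $a\in R$. The \textbf{displacement} of a product of symbols of one level is the sum of the corresponding formal terms $a[B']$. Let $X$ be the compact space of all maps $x:G\times\{\text{levels}\}\to[r']$, with the action $(hx)(g,\cdot)=x(gh,\cdot)$.

We say that $x\in X$ is \textbf{aligned by} a divisible vector $c$ if the following holds for every $\lambda\in\Lambda$, every chain with $i_d=i$, and all $a_j\in A$, $j>d$. With $\rho=(\lambda c)_{B_d}$, some product $g$ of symbols of level $(B_d,\rho)$ has displacement
$$\sum_{j>d}a_j\frac{(\lambda c)_{B_j}}{\rho}[B_j]$$
and satisfies $x(g,B_d,\rho)=x(1,B_d,\rho)$. This is an open condition on $x$.

\begin{lemma}\label{recurrence}
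There are a finite set $\cC$ of divisible vectors and $\delta>0$ such that, for every $G$-invariant Borel probability measure on $X$, the points aligned by some $c\in\cC$ have measure at least $\delta$.
\end{lemma}

\begin{proof}
It suffices to find an aligned point in every minimal subsystem $Y$ of $X$. Indeed, then every orbit meets the open set of aligned points. By compactness, $X$ is covered by $n$ sets, each a translate of the set of points aligned by some $c$. We take these vectors $c$ and $\delta=1/n$.

Put $c_j=1$ for $j\ge i$, and $O_i=Y$. For $a=i-1,\dots,1$ we choose $c_a$ and a nonempty open set $O_a\subseteq O_{a+1}$ of $Y$. First shrink $O_{a+1}$ to a nonempty open set $O'_a$ on which $x(1,B,(\lambda c)_B)$ is constant, for each $\lambda\in\Lambda$ and each $B$ with head $i$ and $\min B>a$. We will take
$$c_a=\xi\prod_{j>a}c_j,\qquad\xi=\sum_{n\in\alpha}t^n,$$
for a finite nonempty set $\alpha$.

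Consider $B'$ following $B$ with $\min B'=a$, together with $\lambda\in\Lambda$ and $a'\in A$. Put $\rho=(\lambda c)_B$. Then $a'(\lambda c)_{B'}/\rho=\xi b$, where $b\in R$ does not depend on $\alpha$. The product $\prod_{n\in\alpha}g(B,\rho,B',t^nb)$ has displacement $\xi b[B']$. By Theorem \ref{nilpotent} we can choose $\alpha$ so that some point of $O'_a$ is sent into $O'_a$ by all of these finitely many products. Let $O_a$ be the set of such points.

Now let $x\in O_1$, and take $\lambda$, a chain and coefficients $a_j$ as in the definition of alignment. Let $g_j$ be the product constructed for $B_j$ and $a_j$ at stage $\min B_j$. These stages decrease as $j$ increases. So applying $g_k,g_{k-1},\dots,g_{d+1}$ in turn takes $x$ into $O'_a$ for $a=\min B_{d+1}$. This set also contains $x$, and the color at level $(B_d,(\lambda c)_{B_d})$ is constant on it. Hence $g=g_{d+1}\cdots g_k$ is as required.
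\end{proof}

\subsection{Alignment}
In the next statement it is essential that $\cC$ and $\delta$ do not depend on $D$, $\eta$ or $w$.

\begin{prop}\label{align}
There are a finite set $\cC$ of divisible vectors and $\delta>0$ such that the following holds for every $D$ and all large $w$. Take any standard power $Q$ of $W$, any scales, any $\eta>0$, and any internal functions $S$, indexed as in Proposition \ref{models}, that satisfy part (i) of that proposition. Then with probability at least $\delta$ over $z_1,\dots,z_m$ there is $c\in\cC$ such that, for every chain, every color and every sum form $L$, the model $S$ for the index $d=d(L)$ satisfies
\begin{equation}\label{aligned}
S\big(L(z_{B_1},\dots,z_{B_k})\big)\ge\eta\iff S(z_{B_d})\ge\eta .
\end{equation}
\end{prop}

\begin{proof}
Let $r'=2^{rn}$, where $n$ is the number of chains. For $i=m,\dots,1$, apply Lemma \ref{recurrence} with $\Lambda_i=\cC_{i+1}\cdots\cC_m$, where $\Lambda_m$ consists of the vector of ones. This gives $\cC_i$ and $\delta_i$. Put $\cC=\cC_1\cdots\cC_m$ and $\delta=\prod(\delta_i/3)$.

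\emph{Claim.} Fix $i$ and $b\in\cC_1\cdots\cC_{i-1}$. For almost all $(z_1,\dots,z_{i-1})$, the following has probability at least $\delta_i/2$ over $z_i$. There is $c\in\cC_i$ such that \eqref{aligned} holds for all the vectors $bc\lambda$ with $\lambda\in\Lambda_i$, in all instances with $i_d=i$.

The claim implies the proposition. Sample $z_1,z_2,\dots$ in turn, and after sampling $z_i$ choose $c^{(i)}\in\cC_i$ by the claim, with $b=c^{(1)}\cdots c^{(i-1)}$. With probability at least $\delta$ all steps succeed, and then $c^{(1)}\cdots c^{(m)}$ works for every head.

We turn to the claim. Put $M=\lfloor M_i/2\rfloor$. For fixed $z_1,\dots,z_{i-1}$, on each coset of $H(Q,M)$ the event in the claim is determined by phase polynomials in $z_i$ of degree less than $s'$. Their number is bounded independently of $w$. By \eqref{dual} and \eqref{uniform}, changing the law of $z_i$ from $\theta\mu_{N_i}$ to $\mu_{N_i}$ changes the probability by $o_w(1)$. So we may let $z_i\sim\mu_{N_i}$, and it is enough to prove the bound $\delta_i-o(1)$ conditionally on almost every choice of $z_1,\dots,z_{i-1}$ and of the coset of $z_i$ modulo $V=H(W,M)$. We also condition on the degrees of all the variables.

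\emph{The family attached to a level.} Let $\kappa$ be the vector attached to $b$, and fix a level $(B,\rho)$. Let $\sigma$ be the product of the variables in the tail of $B$, and put $V'=H(W,M+\deg\sigma)$. Multiplication by $\sigma$ identifies $V$ with the subspace $H(W\sigma,M+\deg\sigma)$ of $V'$. For $B'$ following $B$, put
$$u_{B'}=\frac{\kappa_{B'}}{\kappa_B}z_{B'}.$$
By \eqref{ratio}, all standard multiples of $u_{B'}$ lie in $V'$.

Consider the models for the block $B$ and the constant $\kappa_B\rho$, over all chains and colors. A model that has not been defined is taken to be $0$. The coset $\sigma z_i+V'$ is a union of standardly many cosets of $H(Q,M+\deg\sigma)$. On it, these models are therefore functions of finitely many phase polynomials of degree at most $s'$. To see this, extend the polynomials from each small coset by a linear projection, and add linear forms that distinguish the small cosets.

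Let $\fF$ be the countable group generated from these polynomials by two kinds of operations. The first is translation by a standard multiple of some $u_{B'}$. The second is defined for $P$ of degree at most $j$: fix internally a shortest list of polynomials of degree less than $j$ that determine $P$, if there is one, and adjoin its entries of standard index. We normalize all polynomials to take values in $p^{-s'}\Z/\Z$. By Theorem \ref{polys}(iii), $\fF$ satisfies hypothesis (a) of Lemma \ref{lift}.

Next we check that hypothesis (b) holds almost surely. Each member of $\fF$ is the value of one of countably many internal functions of the coset $\sigma z_i+V'$ and of the variables outside $B$. These data are independent of $\sigma$, because every possible coset contains the same number of multiples of $\sigma$.

Fix the data and a member $P$ with $d^jP$ not biased on $V'$. Two independent copies of $\sigma$ are coprime with probability $1-o(1)$. Indeed, they are coprime to $WW_1$, and any other $\ell$ divides $\sigma$ with probability $O(|W|w_1/|\ell|)$, while $w_1^2\sum_{\deg\ell>w_1}|\ell|^{-2}=o(1)$. So any set of $\sigma$ of positive measure contains $j+1$ pairwise coprime elements. By Lemma \ref{coprime}, $d^jP$ is not biased on $\sigma V$ for almost all $\sigma$. The failure of (b) for a given internal function is a Loeb measurable event. Fubini's theorem for Loeb measures now shows that (b) holds almost surely, for all members of $\fF$ and all levels at once.

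\emph{The action of $G$.} Fix $z_1,\dots,z_{i-1}$ and a coset of $V$ for which (b) holds at every level, and identify the coset with $V$. For each symbol $g(B,\rho,B',a)$, Lemma \ref{lift} gives a symmetry that acts on the family of level $(B,\rho)$ as translation by $au_{B'}$. The symmetries form a nilpotent group of class at most $s'$. So this assignment extends to a map $g\mapsto U_g$ on $G$ with $U_{gh}=U_hU_g$.

Let $\phi_{B,\rho}:V\to[r']$ record, as a function of $z_i$, which of the models of level $(B,\rho)$ are at least $\eta$ at $z_B$. The formula $x(g,B,\rho)=U_g\phi_{B,\rho}$ defines a random point of $X$. Its law is $G$-invariant, because each $U_h$ preserves the measure. If $g$ is a product of symbols of level $(B,\rho)$ with displacement $\sum a_{B'}[B']$, then $U_g\phi_{B,\rho}$ records the same information at the point $z_B+\sum a_{B'}u_{B'}$.

So if $x$ is aligned by $c$, then \eqref{aligned} holds for all the vectors $bc\lambda$ with $\lambda\in\Lambda_i$, whenever $i_d=i$. Lemma \ref{recurrence} completes the proof of the claim.
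\end{proof}

\section{Finding the patterns}

\subsection{Polynomial rings}
We can now prove the following statement. Its case $A=\{0,1\}$ is Theorem \ref{main}.

\begin{theorem}\label{general}
Let $A\subseteq\F[t]$ be finite and $k\ge2$. For every finite coloring of $\F[t]$ there are $x_1,\dots,x_k$ with $\deg x_1>\dots>\deg x_k>0$ such that all the elements
$$\prod_{j\in I}x_j\quad(\emptyset\ne I\subseteq[k]),\qquad x_d+\sum_{j>d}a_jx_j\quad(d\in[k],\ a_j\in A)$$
have the same color.
\end{theorem}

\begin{proof}
We may assume that $0,1\in A$. Take $m$ from Lemma \ref{ramsey}, then $s$ and $C$ from Proposition \ref{count}, and then $\cC$ and $\delta$ from Proposition \ref{align}. Let $n_0$ be the number of quadruples consisting of a chain, an index $d<k$, a vector in $\cC$ and a color. Let $n_1$ be the number of sum forms for one chain and one vector. Put $\eta=\delta/(8n_0)$, and choose $0<\varepsilon\le\eta$ with
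$$n_1C\varepsilon^{1/C}\le\frac{\delta\eta^{n_1}}{4n_0}.$$
Take $D$ from Proposition \ref{models}. Finally let $w$ be large, and take the scales and the models from that proposition.

Fix one of the $n_0$ quadruples, with color $\gamma$ and model $S$. By \eqref{law} and Proposition \ref{models}(iii), the probability that $\chi(\kappa_{B_d}z_{B_d})=\gamma$ and $S(z_{B_d})<\eta$ is at most $2\eta+o(1)$. So with probability at least $\delta/2$, none of these $n_0$ events occurs and the conclusion of Proposition \ref{align} holds for some $c\in\cC$.

For such an outcome, color each $I\subseteq[m]$ by $\chi(\kappa_Iz_I)$. Lemma \ref{ramsey} gives a chain for which all subset products of the elements $\kappa_{B_d}z_{B_d}$ have one color $\gamma$. The models $S_d$ for this chain, this vector and this color satisfy $S_d(z_{B_d})\ge\eta$. By \eqref{aligned}, $S_{d(L)}(L(z_{B_1},\dots,z_{B_k}))\ge\eta$ for every sum form $L$.

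Some choice of the chain, of $c$ and of $\gamma$ occurs in this way with probability at least $\delta/(2n_0)$. Fix it, and let $g_I(y)$ be the indicator that $y\prod_{j\in I}\kappa_{B_j}$ has color $\gamma$. The blocks of a chain are disjoint, so \eqref{law} gives
$$\E_{y_d\sim\mu_d}\prod_d\nu_d(y_d)\prod_Ig_I(y_I)\prod_LS_{d(L)}(L(y))\ge\frac{\delta\eta^{n_1}}{2n_0}-o(1).$$

Replace the factors $S_{d(L)}$ one at a time by the functions $f_d(y)=\nu_d(y)1_{\chi(\kappa_{B_d}y)=\gamma}$, $d=d(L)$. The functions $S_d$, $f_d$ and $f_d-S_d$ are all bounded in absolute value by $2\bar\nu_d$. By Propositions \ref{count} and \ref{models}(ii), the total change is at most $n_1C\varepsilon^{1/C}+o_w(1)$. For large $w$ the new average is therefore positive.

Take $y$ at which the integrand is positive, and put $x_d=\kappa_{B_d}y_d$. All the subset products of the $x_d$ have color $\gamma$, and so do all the sums $\kappa_{B_d}L(y)$. The degrees of the $x_d$ are positive and strictly decreasing. By transfer, such elements also exist in $R$.
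\end{proof}

\subsection{Other domains}

\begin{proof}[Proof of Corollary \ref{domains}]
Fix $r$ and $k$. The assertion is a first-order sentence about a ring with $r$ unary predicates. By the compactness theorem it suffices to prove it for infinite integral domains.

A domain of characteristic zero contains $\N$, and the assertion for it is the theorem of \cite{openai}. A domain of characteristic $p$ with an element transcendental over $\F_p$ contains $\F_p[t]$, and Theorem \ref{main} applies.

The remaining domains are the infinite algebraic extensions of $\F_p$. By Theorem \ref{main} and compactness, there is a finite set $E\subseteq\F_p[t]$ in which every $r$-coloring already contains the pattern. An infinite algebraic extension has elements of arbitrarily large degree over $\F_p$. Evaluation at an element of large enough degree is a ring homomorphism that is injective on $E\cup\{0\}$. Pull the coloring back to $E$, and take the image of the pattern found there.
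\end{proof}

\section{Open problems}

Proposition \ref{count} uses the linearity of the sums. Bowen and Sabok \cite{bs} asked about polynomial shifts over $\mathbb{Q}$, and the same can be asked here.

\begin{question}
Let $\mathcal Q$ be a finite set of polynomials with coefficients in $\F[t]$ and zero constant term. Does every finite coloring of $\F[t]$ admit nonconstant $x,y$ such that $\{x,y,xy\}\cup\{x+f(y):f\in\mathcal Q\}$ is monochromatic?
\end{question}

Our proof gives no explicit bound.

\begin{question}
How large must $n$ be, in terms of $r$, for every $r$-coloring of the nonconstant elements of $\F_2[t]$ of degree at most $n$ to contain a monochromatic set $\{x,y,x+y,xy\}$?
\end{question}

Finally, in $\Z[t]$ the pattern provided by Corollary \ref{domains} may consist of constants. Whether it can be found among the nonconstant polynomials is closely related to a conjecture of Alweiss \cite{alweisspoly}. Our method does not reach this problem, because it relies on a typical element having many small irreducible factors.

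\begin{thebibliography}{99}

\bibitem{alweiss} R. Alweiss, \emph{Monochromatic sums and products over $\mathbb{Q}$}, arXiv:2307.08901.

\bibitem{alweisspoly} R. Alweiss, \emph{Monochromatic sums and products of polynomials}, Discrete Anal. 2024:5.

\bibitem{bl} V. Bergelson and A. Leibman, \emph{Topological multiple recurrence for polynomial configurations in nilpotent groups}, Adv. Math. 175 (2003), 271--296.

\bibitem{bm} V. Bergelson and J. Moreira, \emph{Ergodic theorem involving additive and multiplicative groups of a field and $\{x+y,xy\}$ patterns}, Ergodic Theory Dynam. Systems 37 (2017), 673--692.

\bibitem{bowen} M. Bowen, \emph{Monochromatic products and sums in 2-colorings of $\mathbb N$}, Adv. Math. 462 (2025), 110095.

\bibitem{bs} M. Bowen and M. Sabok, \emph{Monochromatic products and sums in the rationals}, Forum Math. Pi 12 (2024), e17.

\bibitem{cfz} D. Conlon, J. Fox and Y. Zhao, \emph{A relative Szemer\'edi theorem}, Geom. Funct. Anal. 25 (2015), 733--762.

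\bibitem{dk} P. Dodos and V. Kanellopoulos, \emph{Uniformity norms, their weaker versions, and applications}, Acta Arith. 203 (2022), 251--270.

\bibitem{et} T. Eisner and T. Tao, \emph{Large values of the Gowers--Host--Kra seminorms}, J. Anal. Math. 117 (2012), 133--186.

\bibitem{gowers} W. T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. 42 (2010), 573--606.

\bibitem{grs} R. Graham, B. Rothschild and J. Spencer, \emph{Ramsey theory}, 2nd ed., Wiley, 1990.

\bibitem{gs} B. Green and T. Sanders, \emph{Monochromatic sums and products}, Discrete Anal. 2016:5.

\bibitem{gt} B. Green and T. Tao, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. 167 (2008), 481--547.

\bibitem{hindman} N. Hindman, \emph{Partitions and sums and products of integers}, Trans. Amer. Math. Soc. 247 (1979), 227--245.

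\bibitem{hk} B. Host and B. Kra, \emph{Nonconventional ergodic averages and nilmanifolds}, Ann. of Math. 161 (2005), 397--488.

\bibitem{lovett} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. 2019:7.

\bibitem{moreira} J. Moreira, \emph{Monochromatic sums and products in $\mathbb N$}, Ann. of Math. 185 (2017), 1069--1090.

\bibitem{openai} OpenAI, \emph{Monochromatic finite sums and products in the positive integers}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{rttv} O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan, \emph{Dense subsets of pseudorandom sets}, Proc. 49th IEEE Symposium on Foundations of Computer Science (2008), 76--85.

\bibitem{richter} F. K. Richter, \emph{Sums and products in sets of positive density}, arXiv:2507.00515.

\bibitem{rt} F. K. Richter and K. Tsinas, \emph{Density regularity of $\{x,x+y,xy\}$ in the integers}, arXiv:2609.30410.

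\bibitem{rosen} M. Rosen, \emph{Number theory in function fields}, Graduate Texts in Mathematics 210, Springer, 2002.

\bibitem{tz} T. Tao and T. Ziegler, \emph{The inverse conjecture for the Gowers norm over finite fields in low characteristic}, Ann. Comb. 16 (2012), 121--188.

\bibitem{concat} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016:13.

\end{thebibliography}

\end{document}
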